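# New stability boundaries for periodic orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** L. Shilnikov, A. Shilnikov and Turaev conjectured that the Turaev–Shilnikov blue sky catastrophe completes the list of codimension-one stability boundaries for periodic orbits of flows. We construct infinitely many new boundaries in every dimension at least four. On them, the unstable manifold of a saddle-node periodic orbit returns to that orbit with degree $m\le-2$; the known boundary has $m=0$. We show that no other degree is possible. We also construct a blue sky catastrophe whose limit contains no periodic orbit and no equilibrium, and which one-parameter families meet with positive probability.

## 1. Introduction

Vector fields are $C^\infty$, and closeness means $C^R$-closeness on a large ball for a sufficiently large finite $R$. A periodic orbit is *stable* if its multipliers lie strictly inside the unit circle.

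### Known results

How can a stable periodic orbit disappear or lose stability in a typical one-parameter family? Six ways are classical: the fold, period doubling, the torus bifurcation, collapse into an equilibrium, and homoclinic loops to a saddle or to a saddle-node equilibrium. In all six the length of the orbit stays bounded.

Palis and Pugh [PP] asked about the *blue sky catastrophe*, in which the period tends to infinity away from equilibria. The examples of Fuller [Fu] and Medvedev [Me] do not give a codimension-one stability boundary. Turaev and Shilnikov [TS, ST] found one in 1995, and it became the seventh entry of the list.

By a *blue sky boundary* we mean a hypersurface $\Sigma$ in an open set of vector fields with the following property. Every field $X$ on one side of $\Sigma$ has a stable periodic orbit $L(X)$. This orbit and its minimal period depend continuously on $X$, the orbit stays in a fixed compact set free of equilibria, and its period and length tend to infinity as $X\to\Sigma$.

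Let $L$ be a nondegenerate saddle-node periodic orbit in $\mathbb R^n$ whose other multipliers lie inside the unit circle. We call $L$ a *homoclinic saddle-node* if every orbit in $W^u(L)\setminus L$ returns to $L$ from the node side. The flow carries a loop in $W^u(L)\setminus L$ parallel to $L$ back into a tubular neighbourhood of $L$, where it is homotopic to $m$ times $L$. The integer $m$ is the *degree*. It is an invariant of topological equivalence.

Take a transversal unfolding in which $L$ disappears for $\mu>0$. By the reduction theorem of Turaev and Shilnikov ([TS, ST], [SSTC, Ch. 12]), the return map to a cross-section $S^1\times D^{n-2}$ has the form
$$T_\mu(\theta,y)=\big(\omega(\mu)+F(\theta,y),\,0\big)+o(1)\quad\text{in }C^1,\tag{1}$$
where $\omega(\mu)$ tends continuously and monotonically to $+\infty$ as $\mu\downarrow0$. The *essential map* $f=F(\cdot,0)$ of $S^1=\mathbb R/\mathbb Z$ has degree $m$. Write $f_\omega=\omega+f$. The following cases are known [TS, ST, SSTC, IL].

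- If $m=0$ and $|f'|<1$, there is a blue sky boundary. This is the seventh entry.
- If $f$ is a diffeomorphism, a torus or a Klein bottle is born. On the Klein bottle, Medvedev's orbit generically loses stability infinitely many times.
- If $|m|\ge2$ and $|f'|>1$, a Smale–Williams solenoid is born. All its periodic orbits are saddles.

In [SST] it is conjectured that the first case "closes the list of main stability boundaries for periodic orbits (i.e. any new stability boundary will be of codimension higher than 1)". To my knowledge, no further boundary has been found since 1995.

### New results

**Theorem 1.** For every $n\ge4$ and $m\le-2$ there is a blue sky boundary for flows in $\mathbb R^n$ consisting of fields with a homoclinic saddle-node of degree $m$. The stable orbit accumulates on the unstable manifold of this saddle-node.

Thus the conjecture is false, and there are infinitely many topologically distinct stability boundaries of codimension one.

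For the converse we use a genericity condition on $f$:

**(G)** Every nonhyperbolic periodic orbit of the family $f_\omega$ is a nondegenerate fold or flip, unfolded transversally by $\omega$.

**Theorem 2.** Suppose a homoclinic saddle-node satisfies (G). Suppose also that a transversal unfolding has a continuous branch of stable periodic orbits, defined for all small $\mu>0$ and accumulating only on $W^u(L)$. Then either $m=0$ and $|f'|<1$, or $m\le-2$.

So **the degrees that occur on blue sky boundaries are exactly $0,-2,-3,-4,\dots$**. In $\mathbb R^3$ the cross-section is an annulus, which forces $|m|\le1$. Hence the dimension in Theorem 1 is optimal.

One could weaken the conjecture by counting all homoclinic saddle-nodes as a single type. The next theorem shows that this version fails if "typical" is understood in the sense of measure.

**Theorem 3.** Let $q\ge2$, $n\ge q+2$ and $\varepsilon>0$. There is a nonempty open set of families $X_{\mu,a}$ of vector fields in $\mathbb R^n$, with $|\mu|\le\frac12$ and $a\in[1,2]^q$, with the following property. For each family there are a $C^1$ function $\mu_*(a)$ and a compact set $\mathcal A\subset[1,2]^q$ of measure greater than $1-\varepsilon$ such that, for every $a\in\mathcal A$:

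1. For small $\mu-\mu_*(a)>0$ there is a continuous, bounded branch of stable periodic orbits. Their period and length tend to infinity as $\mu\downarrow\mu_*(a)$.
2. The accumulation set of this branch contains a quasi-periodic $q$-torus, but no periodic orbit and no equilibrium of $X_{\mu_*(a),a}$.

These catastrophes fill a subset of positive measure in a hypersurface, and they cannot be removed by perturbing the family. Global bifurcations of saddle-node tori were considered in [ST] as a source of hyperbolic attractors. The local theory of such tori is due to Chenciner [C] and Braaksma, Broer and Huitema [BBH]. Theorem 3 combines these ideas with a uniform estimate for the passage through the vanishing torus.

I do not claim that the enlarged list is complete. In particular, it remains open whether a blue sky boundary must contain fields with a saddle-node periodic orbit.

The main work is the following statement about circle maps. A *permanent sink* of $f$ is a periodic orbit of $f_\omega$ which exists for all $\omega\in\mathbb R$, depends continuously on $\omega$, has constant minimal period, and always has multiplier in $(-1,1)$.

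**Theorem 4.** A smooth circle map of degree $m$ with a permanent sink exists if and only if $m=0$ or $m\le-2$. For $m\le-2$ it can be chosen without critical points.

The difficulty for $m\le -2$ is that every point of the sink travels around the whole circle as $\omega$ grows, while $f$ expands on average. We first arrange that, at each value of $\omega$, some point of the orbit stands still. We then insert flat pieces into $f$ where these points stand.

## 2. Permanent sinks in degree $m\le-2$

### 2.1. The orbit equations

Put $d=-m\ge2$ and $N=d+1$. Let $\mathcal H$ be the set of continuous nondecreasing functions with $h(u+d)=h(u)+1$. Subsets of the $u$-axis are taken modulo $d$.

Given an **odd** $k$ and an *itinerary* of integers $p_i$, $i\in\mathbb Z/k$, consider
$$u_i+\theta_{i+1}=\omega+p_i,\qquad \theta_i=h(u_i).\tag{2}$$
If $h$ is invertible, (2) describes a periodic orbit of $f_\omega$ for the degree-$m$ map $f=-h^{-1}$. We use four elementary facts.

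**(A) Existence.** A composition of an odd number of continuous nonincreasing maps of $\mathbb R$ has exactly one fixed point. So (2) has a unique solution, and it is continuous in $(\omega,h)$. It satisfies $u_i(\omega+N)=u_i(\omega)+d$, so we regard $\omega$ as a point of $\mathbb R/N\mathbb Z$. The same holds if $\theta_i=h(u_i)$ is replaced by $u_i=-f(\theta_i)$, with $f$ continuous, nonincreasing and of degree $m$.

**(B) Speeds.** If $h\in C^1$, put $s_i=h'(u_i)$. The solution is $C^1$ in $\omega$, and
$$u_i'=1-s_{i+1}u_{i+1}'.$$
If $h'\le1$, then $0\le u_i'\le1$, because the maps $v\mapsto1-s_iv$ preserve $[0,1]$.

**(C) Response.** For $e\in\mathbb R^k$, let $v=\mathcal R_\omega e$ solve
$$v_i=-s_{i+1}v_{i+1}-e_{i+1}.$$
The entries of $\mathcal R_\omega$, and the speeds $u_i'$, are polynomials in the $s_l$ divided by $1+\prod_l s_l$. The $i$-th diagonal entry of $\mathcal R_\omega$ is $-\prod_{l\ne i}s_l\big/(1+\prod_l s_l)$.

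**(D) Separation.** Let $(\vartheta_i)$ solve $d\vartheta_i+\vartheta_{i+1}=p_i$. Call the itinerary *separating* if the $k$ numbers $N\vartheta_i$ are distinct modulo 1. For such an itinerary, a strictly increasing $h$, and $t\in\mathbb Z$,
$$u_i(\omega+t)\equiv u_{i'}(\omega)\pmod d\quad\Longrightarrow\quad i=i'\ \text{ and }\ N\mid t.$$
Indeed, (2) shows inductively that the numbers $r_l=\theta_{i+l}(\omega+t)-\theta_{i'+l}(\omega)$ are integers satisfying $r_{l+1}+dr_l=t+p_{i+l}-p_{i'+l}$. The only $k$-periodic solution has $r_0=t/N+\vartheta_i-\vartheta_{i'}$, which gives the claim. In particular, the orbit has minimal period $k$.

**Lemma 5.** There exist an odd $k$, a separating itinerary, a function $h\in\mathcal H\cap C^1$ with $h'>0$, finitely many closed arcs $I_j$ covering $\mathbb R/N\mathbb Z$, indices $i_j$, and distinct points $a_j\in\mathbb R/d\mathbb Z$, such that:

1. $u_{i_j}=a_j$ on $I_j$.
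2. Only finitely many $\omega\notin I_j$ have $u_i(\omega)=a_j$ for some $i$.
3. Given functions $g_j\in C(I_j)$, there is a continuous $d$-periodic $\psi$ such that, for every $j$,
$$\big[\mathcal R_\omega\big(\psi(u_l(\omega))\big)_l\big]_{i_j}=g_j(\omega)\quad\text{on }I_j.$$

We prove the lemma in §§2.2–2.4. A *plateau* of $h$ is a maximal nontrivial interval on which $h$ is constant.

### 2.2. An orbit with slowly moving points

The aim of this step is to produce, at every $\omega$, orbit points that move slowly through pairwise disjoint intervals. We will later adjust $h$ independently on these intervals.

Put $\rho=1/(4N)$ and $K=4d$. Let $B$ be the union of the closed intervals of radius $\rho/4$ about $0$ and $d\rho$. Choose a smooth $h_*\in\mathcal H$ such that $0<h_*'\le1$, $h_*(u)=u/d$ outside $B$, and $h_*'=1$ on an open neighbourhood $B_0\subset B$ of $\{0,d\rho\}$.

Call a finite sequence $(w_l)$ a *segment at $\omega$* if $w_l+h(w_{l+1})\equiv\omega\pmod1$. For every $\omega$, the function $h_*$ has a segment $(x,u,y)$ with $u\in\{0,d\rho\}$ and $x,y\notin B$. Indeed, $h_*(B)$ and $h_*(B)+d\rho$ are disjoint modulo 1, so one choice of $u$ gives $y\notin B$. The point $x$ is prescribed only modulo 1. It therefore has $d\ge2$ possible values modulo $d$, and at most one lies in $B$.

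For $\omega'$ near $\omega$ and small $\epsilon$, the triple
$$(x+\epsilon,\ u-\epsilon+\omega'-\omega,\ y+d\epsilon)$$
is a segment at $\omega'$, with middle point in $B_0$ and end points outside $B$. Cover $\mathbb R/N\mathbb Z$ by finitely many open arcs of length less than 1 on whose closures this holds. For each arc choose $4K$ values of $\epsilon$ and give them colours $0,\dots,K-1$, four of each. We obtain a finite coloured list $(J_\nu,x_\nu,y_\nu)$ of arcs and end points.

For a generic choice of the numbers $\epsilon_\nu$:

- all the points $x_\nu,y_\nu$ are distinct modulo $d$;
- $1$ and the numbers $x_\nu/d$ are rationally independent;
- the sets $E_\nu=x_\nu/d+\bigcup_{\nu'}\{x_{\nu'},y_{\nu'}\}+\mathbb Z$ are pairwise disjoint.

For the last property, note that $\epsilon_\nu$ enters the elements of $E_\nu$ with a noninteger coefficient, and enters the elements of the other sets with an integer coefficient.

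Let $W$ be the complement of $B$ and of small disjoint closed intervals about the points $x_\nu,y_\nu$. Call $\nu$ *available at $\omega$* if $\omega\in J_\nu$ and $\omega-x_\nu/d\in W+\mathbb Z$. Each $\omega$ lies in at most one $E_\nu$. By compactness, if the removed intervals are small enough, at least three indices of each colour are available at every $\omega$.

Modify $h_*$ smoothly inside the removed intervals to create a plateau $V_\nu$ centred at $x_\nu$ and a plateau centred at $y_\nu$. Give them the values $x_\nu/d$ and $y_\nu/d$, and keep the derivative in $(0,1)$ on the rest of these intervals. On $B$, replace $h_*$ by a convex combination of $h_*$ and $u/d$, so that its slope on $B_0$ becomes $1-\sigma$. Call the result $h_1$. It satisfies $\max h_1'<1$.

If the plateaus are short enough, and then $\sigma>0$ is small enough, the following hold for $\omega\in\overline{J_\nu}$:

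**(a)** There is a segment $(\xi_\nu(\omega),u,y_\nu)$ with $u\in B_0$, where $\xi_\nu$ is affine with slope $\sigma$ and takes values in $\operatorname{int}V_\nu$.

**(b)** Every segment $(w,w')$ with $w\in V_\nu$ has $w'\in B_0$.

For each colour, choose finitely many closed arcs $A$ whose interiors cover $\mathbb R/N\mathbb Z$, each meeting only its two neighbours. Take them shorter than a quarter of every plateau. Also take them so short that three indices of that colour are available throughout $A$, with a continuous choice of the corresponding point of $W$. Assign one such index $\nu(A)$ to each arc, giving different indices to neighbours. Then
$$\text{the intervals }\xi_{\nu(A)}(A),\text{ over all arcs of all colours, are pairwise disjoint.}\tag{3}$$

We now choose the itinerary. For each $A$, pick $\omega_A\in A$ and a segment $(w_0,\dots,w_L)$ at $\omega_A$ in which $w_1$ is the chosen point of $W$ and $(w_2,w_3,w_4)$ is the segment in (a). It can be extended to any length $L$ because $h_1$ is onto. Represent $w_l$ in $[0,d)$ and $\omega_A$ in $[0,N)$. The integers $w_l+h_1(w_{l+1})-\omega_A$ then form a word with entries bounded independently of $L$. Concatenate these words and append zeros to reach a large prime length $k$.

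The numbers $N\vartheta_i$ form a periodic orbit of multiplication by $-d$ modulo 1. Since $k$ is prime, the itinerary is separating unless $N^2\vartheta_0\in\mathbb Z$. In that case replace one appended zero by 1. This changes $\vartheta_0$ by $\pm d^e/(d^k+1)$ for some $e\ge0$, and so makes the itinerary separating.

Since $\max h_1'<1$, the solution of (2) for $\omega\in[0,N]$ is bounded independently of $L$ and $k$. Let $i_A$ be the position where the word of $A$ starts. Contraction along that word gives
$$|u_{i_A+4}(\omega_A)-w_4|\le C(\max h_1')^{L-4}.$$
For large $L$, (B) shows that $u_{i_A+4}$ stays in the interior of its plateau throughout $A$. Hence, with $\nu=\nu(A)$, on $A$ we have
$$u_{i_A+2}=\xi_\nu(\omega),\qquad u_{i_A+1}\in W,\qquad u_{i_A+1}\equiv\omega-x_\nu/d\pmod 1.\tag{4}$$

The itinerary is now fixed. By (A), property (4) survives any uniformly small modification of $h_1$ inside $W$.

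### 2.3. Standing points

Fix a compact set $W_0\subset W$ whose interior contains all the ranges $u_{i_A+1}(A)$. Write $\|\cdot\|$ for the distance to $\mathbb Z$. By Kronecker's theorem there are arbitrarily large integers $M$ with
$$\big\|Mx_\nu/d-\operatorname{colour}(\nu)/K\big\|<1/(4K)\quad\text{for all }\nu.$$
A *cell* is a closed interval of length $1/M$ which is centred at a point of $M^{-1}\mathbb Z$ and contained in $W_0$. Its *ramp* is its central closed subinterval of length $2/(KM)$.

Since $2/K<1/d$, we can modify $h_1$ smoothly in the interior of each cell so that its derivative is $1$ on the ramp and lies in $(0,1)$ on the rest of the cell. Call the result $h_0$. Then $|h_0-h_1|\le1/M$.

For an arc $A$ and a ramp $G$, call the set $\{\omega\in A:u_{i_A+1}(\omega)\in G\}$ a *window* if it is nonempty and lies in $\operatorname{int}A$. For large $M$, the interiors of the windows cover $\mathbb R/N\mathbb Z$. Indeed, given $\omega$, choose a colour $r$ with $\|M\omega-r/K\|\le1/(2K)$, and an arc $A$ of that colour containing $\omega$ with a margin independent of $M$. By (4), $\|Mu_{i_A+1}(\omega)\|<1/K$.

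Enumerate the windows as $I_j$. Each comes with an index $i_j=i_A$, a ramp $G_j$, and a plateau $P_j=V_{\nu(A)}$. The *offset* $c(G)$ of a ramp is the constant value of $u-h_0(u)$ on it, which is well defined modulo 1. By (2), $u_{i_j}$ is constant on $I_j$, with value
$$a_j\equiv h_0(P_j)+c(G_j)\pmod1.$$
The offsets can be varied independently, by adding to $h_0$ small multiples of bump functions supported in the cells and equal to 1 near the ramps.

**Claim.** For large $M$ and almost all small changes of the offsets,
$$u_i(\omega)=a_j,\quad u_i'(\omega)=0\quad\Longrightarrow\quad u_{i+1}(\omega)\in G_j,\quad u_{i+2}(\omega)\in P_j.\tag{5}$$

*Proof.* Put $w_r=u_{i+r}(\omega)$. By (B), $w_0'=0$ forces $w_1$ to lie on a ramp and $w_1'=1$. Then either $w_2$ lies on a plateau or $w_2'=0$. In the second case, repeat the argument. Since $k$ is odd, the process stops within $k$ steps; otherwise some speed would equal both 0 and 1.

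Thus, for some $l\le k$, the points $w_1,w_3,\dots,w_{2l-1}$ lie on ramps, with offsets $c_1,\dots,c_l$. The point $w_{2l}$ lies on a plateau, and $h_0'>0$ at $w_2,\dots,w_{2l-2}$. By (2),
$$w_{2r-2}=h_0(w_{2r})+c_r+\text{an integer},\qquad1\le r\le l.\tag{6}$$

For large $M$, no cell contains two of the points $w_1,\dots,w_{2l-1}$ with indices of opposite parity. Suppose that $w_\alpha,w_\beta$, with $\alpha<\beta$, were such a pair. By (2), $h_0(w_{\alpha+1})$ and $h_0(w_{\beta+1})$ are $O(1/M)$-close modulo 1. One of $w_{\alpha+1},w_{\beta+1}$ lies on a ramp, and $h_1(u)=u/d$ near $W_0$. So these two points are $O(1/M)$-close modulo $d$. Iterating at most $2k$ times, we find that the plateau point $w_{2l}$ is $O(1/M)$-close to $W_0$. This is impossible.

Fix the ramps, the plateau and the integers in (6). Then (6) defines $w_0$ as a smooth function of the offsets. Increase at unit rate the offset of every ramp occurring in (6). By the preceding paragraph, this does not change $h_0$ near $w_2,\dots,w_{2l}$. So $w_0$ increases at rate 1 if $l=1$, and at a rate greater than 1 if $l\ge2$. Meanwhile $a_j$ increases at rate 1 if $G_j$ is one of these ramps, and is constant otherwise.

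Therefore the equation $w_0=a_j$ confines the offsets to countably many hypersurfaces, unless $l=1$ and $w_1\in G_j$. In that remaining case the plateau has the same value as $P_j$ modulo 1, so it is $P_j$. ∎

Fix such an $h_0$. The points $a_j$ are distinct: by (5), $a_j$ determines $G_j$ and $P_j$, and these determine the window.

### 2.4. Removing the plateaus

We now make $h'$ positive while keeping the points $u_{i_j}$ exactly stationary. We use two small parameters, choosing first $\eta$ and then $\delta$. Let $s^0=h_0'$, and choose smooth $d$-periodic functions as follows.

- $\chi_A$ takes values in $[0,1]$, is supported in the interior of $\xi_{\nu(A)}(A)$, and equals 1 near $\xi_{\nu(A)}(I_j)$ for every window $I_j$ of $A$.
- $r_0$ takes values in $[0,1]$, is supported close to the plateaus, and equals $1-\sum_A\chi_A$ on them.
- $r_\delta$ takes values in $[0,(1-\eta)^{-1}]$, equals $(1-\eta)^{-1}$ on the ramps, and vanishes outside their $\delta$-neighbourhood.
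- $\zeta\ge0$ is supported in $B_0$ and has integral 1 over a period.

Let $\mathcal K$ be the set of $d$-periodic functions $s\ge0$ with
$$\int_0^ds=1,\qquad\sup|s-s^0|\le\epsilon_0,\qquad\operatorname{Lip}(s)\le\ell.$$
It is convex and compact in $C^0$. For $s\in\mathcal K$, solve (2) with $h(u)=h_0(0)+\int_0^us$.

If $\epsilon_0$ is small, this solution is $C^1$-close to the solution for $h_0$, regardless of $\ell$. So $u_{i_A+2}|_A$ has derivative at least $\sigma/2$, and its range contains $\operatorname{supp}\chi_A$. Let $\tau_A$ be its inverse, and define
$$\hat s=s^0+\eta\Big(r_0+r_\delta+\sum_A\chi_A\,\tau_A'\Big)-\kappa\zeta,\tag{7}$$
where $\kappa=O(\eta)$ is chosen so that $\int_0^d\hat s=1$.

By (C), the map $s\mapsto\hat s$ is continuous in $C^0$, and
$$\sup|\hat s-s^0|\le C\eta,\qquad\operatorname{Lip}(\hat s)\le\operatorname{Lip}(s^0+\eta r_\delta)+C\eta(1+\ell).$$
Here $C$ is independent of $\eta,\delta,\ell$. For small $\eta$ we also have $\hat s\ge c(\eta)>0$, with $c(\eta)$ independent of $\delta$ and $\ell$. So for small $\eta$, any small $\delta$, and large $\ell$, the map preserves $\mathcal K$. Schauder's theorem gives a fixed point $s=h'$. We check that this $h$ satisfies Lemma 5.

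**Property 1.** On a fixed small neighbourhood $\tilde I_j$ of the old window, (7) gives $s_{i_j+2}u_{i_j+2}'=\eta$. Hence
$$u_{i_j+1}'=1-\eta,\qquad u_{i_j}'=1-(1-\eta)\,s(u_{i_j+1}).$$
Redefine $I_j=\{\omega\in\tilde I_j:u_{i_j+1}(\omega)\in G_j\}$. For small $\eta$ these arcs still cover $\mathbb R/N\mathbb Z$. We have $s=(1-\eta)^{-1}$ on the ramps and $s<(1-\eta)^{-1}$ elsewhere. Therefore
$$u_{i_j}'=0\ \text{ on }I_j,\qquad u_{i_j}'>0\ \text{ on }\tilde I_j\setminus I_j.\tag{8}$$
Redefine $a_j$ to be the value of $u_{i_j}$ on $I_j$. These points are still distinct.

**Property 2.** We first show that $u_i(\omega)=a_j$ and $u_i'(\omega)=0$ together imply $\omega\in I_j$.

For $h_0$, (5) shows that such an $\omega$ lies in the old window modulo 1. Then (b) gives $u_{i+3}\in B_0$, so $u_{i+2}'\ge\sigma$ by (B). As $\eta\to0$, the new solution converges in $C^1$ to the old one, uniformly in $\delta$. By compactness, for small $\eta$ every such pair $(i,\omega)$ for $h$ has $u_{i+1}$ close to $G_j$ and $u_{i+2}'>0$.

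The relation $1=s_{i+1}(1-s_{i+2}u_{i+2}')$ now gives $s_{i+1}>1$. By (7), $u_{i+1}$ is within $\delta$ of $G_j$. Since $\omega\equiv a_j+h(u_{i+1})\pmod1$, we get $\omega=\omega'+t+O(\delta)$ with $\omega'\in I_j$ and $t\in\mathbb Z$. Thus
$$u_i(\omega'+t)\equiv u_{i_j}(\omega')+O(\delta)\pmod d.$$
The functions in $\mathcal H$ with the given value at 0 and with slopes in $[c(\eta),2]$ form a compact set. So the separation in (D) is uniform over them. For $\delta$ small enough in terms of $\eta$, it follows that $i=i_j$ and $N\mid t$. Then (8) gives $\omega\in I_j$.

Hence every solution of $u_i(\omega)=a_j$ outside $I_j$ is isolated. By (D) and (8), these solutions do not accumulate on $I_j$. So there are finitely many.

**Property 3.** The intervals $u_{i_j+2}(I_j)$ are disjoint, by (3) and because different windows of one arc are disjoint. Given $g=(g_j)$, set
$$\psi(u_{i_j+2}(\omega))=(1-\eta)g_j(\omega)\quad\text{for }\omega\in I_j.$$
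Extend $\psi$, linearly in $g$, to a continuous function supported in the old plateaus with $\sup|\psi|\le\sup|g|$. On $I_j$, with $i=i_j$, the response $v$ satisfies
$$v_i=-\psi(u_{i+1})+s_{i+1}\big(\psi(u_{i+2})+s_{i+2}v_{i+2}\big)=g_j+O(\eta\sup|g|),$$
because $\psi(u_{i+1})=0$ and $s_{i+2}=O(\eta)$. The resulting operator on $\prod_jC(I_j)$ is close to the identity, so it is onto. This proves Lemma 5. ∎

### 2.5. Inserting flat pieces

A jump of $h$ is a flat piece of $f=-h^{-1}$. We insert jumps near each $a_j$. When another orbit point crosses one of these jumps, it displaces the point that is currently standing. We will confine these displacements to finitely many values, and catch each value by a much smaller jump.

Take the data of Lemma 5, and number the arcs $I_1,I_2,\dots$. Choose smooth $d$-periodic cut-offs $0\le\phi_j\le1$ with disjoint small supports, equal to 1 near $a_j$. By (D) we may assume that $u_l(\omega)\notin\operatorname{supp}\phi_j$ whenever $\omega\in I_j$ and $l\ne i_j$.

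We shall choose a $d$-periodic $\psi\in C^1$, and nondecreasing step functions $H_j$ with finitely many jumps and $H_j(-\infty)=0$. Then we set
$$h^t(u)=h(u)+t\psi(u)+t\sum_j\phi_j(u)\,H_j\Big(\frac{u-a_j}{t}\Big),\tag{9}$$
where $u-a_j$ is measured from the nearest lift of $a_j$.

Let $C_0$ bound the norm of $\mathcal R_\omega$ on $(\mathbb R^k,\max|\cdot|)$. By (C), the diagonal entries of $-\mathcal R_\omega$ lie in an interval $[\lambda_-,\lambda_+]\subset(0,\infty)$.

**Choice of the step functions.** Suppose that $H_b$ and margins $\gamma_b>0$ have been chosen for $b<j$. Define a finite set $S_b(u)$ by
$$S_b(u)=\begin{cases}H_b(\mathbb R),&u=a_b,\\ \{\phi_b(u)H_b(\pm\infty)\},&\pm(u-a_b)>0.\end{cases}$$
It contains every possible limit, as $t\to0$ and $u^t\to u$, of the $b$-th summand in (9) evaluated at $u^t$.

Let $D_j$ be the closure of $I_j\setminus\bigcup_{b<j}I_b$. For $\omega\in D_j$ put
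$$\Xi_j(\omega)=\Big\{(\mathcal R_\omega e)_{i_j}:\ e_l\in\sum_{b<j}S_b(u_l(\omega))\text{ for all }l\Big\}.$$
This set is always finite. By Lemma 5(2), outside a finite subset of $D_j$ it is a single number, which depends continuously on $\omega$ and has one-sided limits at the exceptional points. Such a function is the sum of a continuous function and a step function. Hence there is $g_j\in C(I_j)$ for which
$$Z_j=\bigcup_{\omega\in D_j}\big(\Xi_j(\omega)+g_j(\omega)\big)$$
is a finite set, say $z_1<\dots<z_R$.

Choose numbers $0=\tau_0<\tau_1<\dots<\tau_R$ and $\delta_r$ with
$$\lambda_+\tau_{r-1}<\delta_r<\lambda_-\tau_r.$$
Scale them all down so that the points $z_r-\delta_r$ increase with $r$, and so that $C_0\tau_R<\gamma_b/3$ for all $b<j$. Let $H_j$ jump from $\tau_{r-1}$ to $\tau_r$ at $z_r-\delta_r$.

For every $\lambda\in[\lambda_-,\lambda_+]$, the increasing function $\xi+\lambda H_j(\xi)$ jumps over each $z_r$. So there is $\gamma_j>0$ such that
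$$\operatorname{dist}\big(\xi+\lambda H_j(\xi\pm0),\,Z_j\big)>\gamma_j\quad\text{for all }\xi\in\mathbb R,\ \lambda\in[\lambda_-,\lambda_+].\tag{10}$$
This completes the induction.

By Lemma 5(3) and uniform approximation, choose $\psi\in C^1$ whose response at $i_j$ differs from $g_j$ by less than $\gamma_j/3$ on $I_j$, for every $j$.

**The orbit always meets a flat piece.** For small $t>0$, the function $h^t$ is strictly increasing. The negative of its generalized inverse is a continuous nonincreasing map $f^t$ of degree $m$. This map is constant on each *gap* $(h^t(u-0),h^t(u+0))$. Let $(u_i^t,\theta_i^t)$ be its orbit, as given by (A).

We claim that, for small $t$ and every $\omega$, some $\theta_i^t(\omega)$ lies in a gap. Otherwise there are $t\to0$ and values $\omega_t$ at which none does. Passing to a subsequence, assume that all $\omega_t$ lie in one $D_j$ and converge to $\omega_*\in D_j$.

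At $\omega_t$ we have
$$\theta_l^t=h^t(u_l^t\pm0)=h(u_l^t)+te_l^t,$$
with $e^t$ bounded. Subtract the equations (2) for $h$ and apply the mean value theorem. By (C), the vector $v^t=(u^t(\omega_t)-u(\omega_t))/t$ is bounded, and
$$v^t=\mathcal R_{\omega_*}e^t+o(1).$$
Since $u_{i_j}(\omega_t)=a_j$, the $i_j$-th component of $v^t$ is $\xi^t=(u_{i_j}^t-a_j)/t$. Along a further subsequence, the terms of (9) contribute to this component as follows, up to $o(1)$.

- The terms with $b<j$, together with $\psi$, contribute a number within $\gamma_j/3$ of $Z_j$.
- The term with $b=j$ contributes $-\lambda H_j(\xi^t\pm0)$, for some $\lambda\in[\lambda_-,\lambda_+]$.
- The terms with $b>j$ together contribute at most $\gamma_j/3$ in absolute value, since their supports are disjoint.

So $\xi^t+\lambda H_j(\xi^t\pm0)$ is within $2\gamma_j/3+o(1)$ of $Z_j$. This contradicts (10), and proves the claim.

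**Smoothing.** Fix such a $t$. By compactness, at every $\omega$ some $\theta_i^t$ lies in a gap at a uniformly positive distance from its ends. Convolve $f^t$ with a sufficiently narrow nonnegative smooth kernel. By (A), the resulting smooth nonincreasing map $\tilde f$ has an orbit whose multiplier is $0$ for every $\omega$.

Finally, put $f(\theta)=(1-\epsilon)\tilde f(\theta)-\epsilon d\theta$. Then $f'<0$. For small $\epsilon>0$, the multiplier lies in $(-\frac12,0)$ for every $\omega$, and by (D) the minimal period is $k$. This is the required permanent sink. ∎

## 3. The other degrees

### End of the proof of Theorem 4

If $m=0$ and $|f'|<1$, the fixed point of $f_\omega$ is a permanent sink.

Now let $f$ be any smooth circle map with a permanent sink of period $k$. Lift $f$ and the orbit continuously to $\mathbb R$, so that
$$\theta_{i+1}(\omega)=\omega+f(\theta_i(\omega))+p_i.\tag{11}$$
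The orbit points never collide on the circle, so the differences $\theta_{i+1}-\theta_i$ are bounded. Hence $(1-m)\theta_i=\omega+O(1)$. This excludes $m=1$, and shows that each $\theta_i$ maps $\mathbb R$ onto $\mathbb R$.

**The case $m\ge2$.** Here $\theta_i\to\mp\infty$ as $\omega\to\pm\infty$. Call $\omega$ a *record* for $i$ if $\theta_i(\omega')>\theta_i(\omega)$ for all $\omega'<\omega$. The first time that $\theta_i$ reaches a given level is a record.

Suppose that $\omega$ is not a record for $i$. Then $\theta_i(\omega')=\theta_i(\omega)$ for some $\omega'<\omega$. By (11), $\theta_{i+1}(\omega')<\theta_{i+1}(\omega)$, so $\omega$ is not a record for $i+1$ either. Consequently a record for one index is a record for all.

At a record, every $\theta_i'\le0$, and (11) gives $f'(\theta_i)|\theta_i'|=1+|\theta_{i+1}'|$. Multiplying these equations gives $\prod_i f'(\theta_i)>1$, a contradiction.

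**The case $m=-1$.** Let $x(\omega)<x'(\omega)$ be two continuous branches of the full lifted orbit. The difference $f(x)-f(x')$ never vanishes. It is positive when $x'$ is the smallest zero of $f$, so it is always positive.

Thus $f_\omega$ is an order-reversing bijection of the lifted orbit, which is ordered like $\mathbb Z$. Such a bijection is an involution. It follows that the periodic function $\mathrm{id}+f$ takes equal values at $x$ and $f_\omega(x)$. Choose $\omega$ so that $x$ is a global maximum point of this function. Then so is $f_\omega(x)$, and $f'=-1$ at both points. The multiplier has modulus 1, a contradiction. This proves Theorem 4. ∎

**The case $m=0$.** We record that here $k=1$ and $|f'|<1$. If $k\ge2$, then $f(\theta_0)-f(\theta_1)$ never vanishes. But it is nonnegative when $\theta_0$ is a maximum point of $f$, and nonpositive when $\theta_0$ is a minimum point. So $k=1$. Since $\theta_0$ takes every value, $|f'|<1$ everywhere.

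### Proof of Theorem 2

First, (G) is indeed generic. An orbit of minimal period $k$ violating it satisfies $k+2$ independent conditions on $\omega$ and on the jets of $f$ at $k$ distinct points. There are only $k+1$ unknowns, so the multijet transversality theorem applies. The required variations of $f$ are obtained by perturbing the vector field away from $L$.

By the results just proved, it suffices to show that $f$ has a permanent sink. The stable branch gives a periodic orbit of the map (1), of constant minimal period $k$. By (G), we can choose $\omega_0$ such that all periodic orbits of $f_{\omega_0}$ are hyperbolic.

Take $\mu_l\to0$ with $\omega(\mu_l)\equiv\omega_0\pmod1$. A subsequence of the corresponding orbits converges to a sink of $f_{\omega_0}$. By uniqueness of hyperbolic continuation, this sink has minimal period $k$. Let $[\omega_0,\omega_1)$ be the maximal interval on which it continues as a sink.

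Suppose that $\omega_1<\infty$. By (G), the sink ends at a fold, or loses stability at a flip, or merges at a flip with an orbit of half its period. In each case there are an interval $U$ about the end point and a small $\epsilon>0$ such that:

- the sink has a point in $U$ at $\omega=\omega_1-\epsilon$;
- $f_\omega^k$ has no fixed point on $\partial U$ for $|\omega-\omega_1|\le\epsilon$;
- at $\omega=\omega_1+\epsilon$, every fixed point of $f_\omega^k$ in $U$ is hyperbolic, and none is a sink of minimal period $k$.

For large $l$, decrease $\mu$ from $\mu_l$, and read $\omega(\mu)$ after subtracting the integer $\omega(\mu_l)-\omega_0$. By (1), the stable branch follows the sink up to $\omega_1-\epsilon$, and then cannot leave $U\times D^{n-2}$. At $\omega_1+\epsilon$, that set contains no stable point of minimal period $k$. This is a contradiction.

So $\omega_1=\infty$. The map $f_{\omega_0}$ has only finitely many sinks of period $k$, so the continuation is periodic in $\omega$. It therefore extends to a permanent sink. ∎

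## 4. Flows with a prescribed return map

This section treats periodic orbits ($q=1$) and tori ($q\ge2$) together.

### 4.1. The model

Embed $S=\mathbb T^q\times D^{n-q-1}$ in $\mathbb R^{n-1}$ in the standard way, with coordinates $(\varphi,y)$. Let $g=(g_1,g_2):S\to\operatorname{int}S$ be the restriction of a diffeomorphism of $\mathbb R^{n-1}$ which is isotopic to the identity.

We work in $\mathbb R^{n-1}\times(\mathbb R/6\mathbb Z)$, which embeds in $\mathbb R^n$, and call the last coordinate $x$. Choose a smooth family $X^0_{\mu,a}$ given near $S\times[-2,2]$ by
$$\dot\varphi=a,\qquad\dot y=-\Lambda y,\qquad\dot x=\mu+x^2.$$
On $1\le x\le5$ we require that $\dot x>0$, and that the transition from $S\times\{1\}$ to $\{x=5\}=\{x=-1\}$ is $g$. This is arranged by suspending a suitable isotopy over $2\le x\le4$. Cutting off outside a compact set gives a family on $\mathbb R^n$.

Fix $r$, and take $\Lambda>5$ large in terms of $r$. We use the persistence and smoothness of normally attracting manifolds and their strong stable foliations [Fe, HPS]. These results apply after cutting off the perturbation and closing up the $x$-interval to a circle.

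They give the following. Every family close to $X^0$ has coordinates near $S\times[-\frac32,\frac32]$ in which
$$\dot\varphi=a+Q,\qquad\dot x=\mu+x^2+R,\qquad\dot y=\mathcal B\,y.\tag{12}$$
The coordinates are $C^r$-close to the original ones, jointly with the parameters. The functions $Q,R$ are $C^r$-small and independent of $y$. The matrix function $\mathcal B$ is $C^1$-close to $-\Lambda I$.

### 4.2. The passage estimate

Fix $\gamma>0$. Call $\alpha$ *Diophantine* if $|\alpha\cdot l|\ge\gamma|l|^{-q}$ for all $l\in\mathbb Z^q\setminus\{0\}$. All frequencies below range over a fixed bounded set.

**Lemma 6.** Let $r$ be large in terms of $q$. Consider a one-parameter family close to $X^0_{\mu,\alpha}$, with $\alpha$ Diophantine, written in the form (12) with $a=\alpha$. Assume that
$$Q=O(x),\qquad R=O(x^2)\qquad\text{at }\mu=0.\tag{13}$$

1. At $\mu=0$, every orbit starting in $S\times[-1,1]$ tends to the torus $\{x=0,\ y=0\}$.
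2. For small $\mu>0$, the return map $T_\mu$ of $S\times\{1\}$ is defined, and the return time tends to infinity as $\mu\downarrow0$.
3. For some $\omega=\omega(\mu)\in\mathbb T^q$, the map $T_\mu$ is $C^1$-close to $T^0_\omega=(\omega+g_1,\,0)$. The error tends to zero uniformly as $\mu$ and the distance to the model tend to zero.

*Proof.* Let $\epsilon$ bound the $C^r$ norms of $Q$ and $R$. For $\mu\ge0$ put $\varrho=(x^2+\mu)^{1/2}$. By (13), $\dot x=\varrho^2(1+O(\epsilon))$. Together with the contraction in $y$, this gives statements 1 and 2. The passage time is at least $c\mu^{-1/2}$.

For statement 3, assign order $i+2j$ to a term $b(\varphi)x^i\mu^j\partial_\varphi$, and order $i+2j-1$ to a term $b(\varphi)x^i\mu^j\partial_x$. Orders add under Lie brackets. By (13), every Taylor term of the $(\varphi,x)$-system other than $\alpha\cdot\partial_\varphi$ has order at least 1.

Since $\alpha$ is Diophantine, the equation $\alpha\cdot\partial_\varphi w=b-\int b$ can be solved with a fixed loss of derivatives. Adding $-w(\varphi)x^i\mu^j$ to the relevant coordinate replaces $b$ by its mean, and otherwise changes only terms of higher order. Do this for the terms of orders 1 and 2. The total change of coordinates is $O(\epsilon)$-close to the identity, and it gives
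$$\dot\varphi=\Omega(x,\mu)+O(\epsilon\varrho^3),\qquad\dot x=P(x,\mu)+O(\epsilon\varrho^4).$$
Here $P=\varrho^2(1+O(\epsilon))$, and the $\varphi$-derivatives of the remainders obey the same bounds. Hence
$$\frac{\partial}{\partial\varphi}\Big(\frac{d\varphi}{dx}\Big)=O(\epsilon)$$
uniformly for $\mu>0$.

By Gronwall's inequality, the angular map from $x=-1$ to $x=1$ has derivative $I+O(\epsilon)$. It is therefore $O(\epsilon)$-close in $C^1$ to a translation.

Variations of $(\varphi,x)$ grow at most like $e^{4t}$, while $|y(t)|\le Ce^{-(\Lambda-1)t}$. By the variational equation, the exit value of $y$ and its first derivatives are $O(e^{-(\Lambda-5)t})$, where $t$ is the passage time. This bound includes the contribution from varying the passage time, and it tends to zero with $\mu$.

Finally, the sections $x=\pm1$ in the new coordinates are $C^1$-close to the original ones, and the global transition is $C^1$-close to $g$. Composing the two transitions proves statement 3. ∎

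## 5. Proof of Theorem 1

Take $q=1$ and $a=1$. Let $f$ be the map of degree $m$ constructed in §2, with permanent sink $(\theta_i(\omega))$. Consider the embedded curve
$$\theta\mapsto\big(f(\theta),\ \tfrac12\cos2\pi\theta,\ \tfrac12\sin2\pi\theta,\ 0,\dots,0\big)\in S.$$
For $n=4$ it is a torus knot of type $(m,1)$, so it is unknotted in $\mathbb R^3$. For $n>4$, every embedded circle in $\mathbb R^{n-1}$ is unknotted. Thus an ambient isotopy carries the parametrized core of $S$ to this curve. Precomposing with a contraction of $S$ towards its core gives a map $g$ as in §4.1, with $g_1(\theta,0)=f(\theta)$.

The field $X^0_0$ has the nondegenerate saddle-node orbit $\{x=0,\ y=0\}$. The nearby fields that have a nearby saddle-node form a hypersurface $\Sigma$, which we take small and contractible. By the implicit function theorem, every field close to $X_0^0$ is uniquely of the form
$$X=Y+X^0_\mu-X^0_0,\qquad Y\in\Sigma,\ \mu\text{ small}.$$
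For fixed $Y$, this is a family close to the model. Floquet coordinates along the saddle-node of $Y$ are close to the original coordinates, and they give (13) with $\alpha$ close to 1. So Lemma 6 applies uniformly. In particular, every $Y\in\Sigma$ has a homoclinic saddle-node of degree $m$.

For $\mu>0$, define $\omega(X)$ as the angular component of $T_\mu(w_0)$ minus $g_1(w_0)$, where $w_0\in S$ is a fixed base point. This function is continuous. It lifts to $\mathbb R$ because the side $\mu>0$ is simply connected. By Lemma 6, the return map is as $C^1$-close to $T^0_{\omega(X)}$ as we wish.

The map $T^0_\omega$ has the periodic orbit $(\theta_i(\omega),0)$. Its multipliers are zeros and the number $\prod_i f'(\theta_i)\in(-\frac12,0)$. These maps and orbits form a compact family, parametrized by $\mathbb R/N\mathbb Z$. Hence, after shrinking the neighbourhood, the return map of every $X$ with $\mu>0$ has a unique nearby orbit of period $k$. It is stable and depends continuously on $X$.

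Let $L(X)$ be the corresponding periodic orbit of the flow. By Lemma 6, its period tends to infinity as $X\to\Sigma$. It stays in a compact region where the speed is bounded below, so its length tends to infinity as well.

As $X\to Y\in\Sigma$ along a path, the $y$-coordinates (12) of its points on the section $x=1$ tend to zero. Their angles sweep the whole circle, because $\omega(X)\to\infty$. So the accumulation set of $L(X)$ is the unstable manifold of the saddle-node of $Y$. ∎

## 6. Proof of Theorem 3

We use the following case of Moser's theorem on modifying terms [Mo], in its finitely differentiable, parametrized form [W]; see also [BBH].

**Modifying terms theorem.** Fix $\gamma>0$, an integer $r$, and a compact box of parameters $p=(\alpha,p')$. There is $r'$ with the following property. For every $\epsilon>0$, let $\mathcal P(\varphi,\xi,p)$ be a vector field on $\mathbb T^q\times[-1,1]$ which is sufficiently small in $C^{r'}$, jointly with $p$ in a neighbourhood of the box. Then there is a map
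$$p\mapsto(b_0,b_1,b_2)\in\mathbb R^q\times\mathbb R\times\mathbb R$$
of $C^1$ norm less than $\epsilon$ such that, whenever $\alpha$ is Diophantine, the field
$$(\alpha+b_0)\cdot\partial_\varphi+(b_1+b_2\xi+\xi^2)\,\partial_\xi+\mathcal P$$
is conjugate to a field $(\alpha+O(\xi))\cdot\partial_\varphi+O(\xi^2)\,\partial_\xi$. The conjugacy has the form
$$(\varphi,\xi)\mapsto\big(\varphi+v(\varphi),\ \xi+w_0(\varphi)+w_1(\varphi)\xi\big),$$
with $v,w_0,w_1$ of $C^r$ norm less than $\epsilon$.

Let $g$ be a homothety of $\mathbb R^{n-1}$ which sends $S$ into a small ball inside $S$. Take its ratio so small that $\|Dg_1\|<\frac14$ in the flat metric of $S$. Choose $\gamma$ and a compact set $\mathcal D\subset(1,2)^q$ of Diophantine vectors with measure greater than $1-\varepsilon/2$. Choose $\Lambda$ so large that (12) has the smoothness required by the theorem above and by Lemma 6.

Let $X_{\mu,a}$ be any family sufficiently close to the resulting model. In (12), substitute $x=x_0+\xi$. Apply the modifying terms theorem with $p=(\alpha,a,\mu,x_0)$ and $\mathcal P=Q\cdot\partial_\varphi+R\,\partial_\xi$. The modified field coincides with our $(\varphi,x)$-system when
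$$a-\alpha=b_0(p),\qquad\mu+x_0^2=b_1(p),\qquad2x_0=b_2(p).$$
By the implicit function theorem, these equations have a solution $(a,\mu,x_0)(\alpha)$ which is $C^1$-close to $(\alpha,0,0)$ on a neighbourhood of the cube. Define
$$\mu_*(a(\alpha))=\mu(\alpha),\qquad\mathcal A=a(\mathcal D).$$
Then $\mu_*$ is $C^1$, and $\mathcal A$ is a compact subset of the cube with measure greater than $1-\varepsilon$.

Fix $\alpha\in\mathcal D$ and put $a=a(\alpha)$. Apply the corresponding conjugacy to the whole family $\mu\mapsto X_{\mu,a}$, and shift $\mu$ by $\mu_*(a)$. The result satisfies (13), with bounds uniform in $\alpha$.

By Lemma 6, for small $\mu-\mu_*(a)>0$ the return map sends $S$ into itself and has derivative of norm less than $\frac12$. It therefore has a unique fixed point, which is stable and continuous in $\mu$. The period of the corresponding orbit tends to infinity as $\mu\downarrow\mu_*(a)$. So does its length, since the speed is bounded below.

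The accumulation set of this branch is compact and invariant under $X_{\mu_*(a),a}$. It lies in the union of $S\times[-1,1]$ and the orbit segments joining the face $x=1$ to the face $x=-1$. By Lemma 6(1), every orbit in that region tends to the torus $\{x=0,\ y=0\}$, on which the flow is $\dot\varphi=\alpha$. This flow is minimal and $q\ge2$. Hence the accumulation set contains the torus, and contains no equilibrium and no periodic orbit. ∎

## References

[BBH] B. L. J. Braaksma, H. W. Broer, G. B. Huitema, *Toward a quasi-periodic bifurcation theory*, in Mem. Amer. Math. Soc. 83 (1990), no. 421.

[C] A. Chenciner, *Bifurcations de points fixes elliptiques. I. Courbes invariantes*, Publ. Math. IHÉS 61 (1985), 67–127.

[Fe] N. Fenichel, *Asymptotic stability with rate conditions, II*, Indiana Univ. Math. J. 26 (1977), 81–93.

[Fu] F. B. Fuller, *An index of fixed point type for periodic orbits*, Amer. J. Math. 89 (1967), 133–148.

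[HPS] M. Hirsch, C. Pugh, M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.

[IL] Yu. Ilyashenko, W. Li, *Nonlocal Bifurcations*, Amer. Math. Soc., 1999.

[Me] V. S. Medvedev, *On a new type of bifurcations on manifolds*, Mat. Sb. 113 (1980), 487–492.

[Mo] J. Moser, *Convergent series expansions for quasi-periodic motions*, Math. Ann. 169 (1967), 136–176.

[PP] J. Palis, C. Pugh, *Fifty problems in dynamical systems*, in Lecture Notes in Math. 468, Springer, 1975, 345–353.

[SST] L. P. Shilnikov, A. L. Shilnikov, D. V. Turaev, *Showcase of blue sky catastrophes*, Int. J. Bifurcation Chaos 24 (2014), 1440003; arXiv:1310.5233.

[SSTC] L. P. Shilnikov, A. L. Shilnikov, D. V. Turaev, L. O. Chua, *Methods of Qualitative Theory in Nonlinear Dynamics, Part II*, World Scientific, 2001.

[ST] L. P. Shilnikov, D. V. Turaev, *Simple bifurcations leading to hyperbolic attractors*, Comput. Math. Appl. 34 (1997), 173–193.

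[TS] D. V. Turaev, L. P. Shilnikov, *On blue sky catastrophes*, Dokl. Akad. Nauk 342 (1995), 596–599.

[W] F. Wagener, *A parametrised version of Moser's modifying terms theorem*, Discrete Contin. Dyn. Syst. Ser. S 3 (2010), 719–768.
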